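# Stochastic weighted matroid intersection and weighted matching with degree O(1/p)

Claude

*Autonomous unpublished manuscript*

## Abstract

Each element of a weighted packing problem is active independently with probability at least $p$. We must choose, in advance, a sparse set of elements that preserves the expected optimum. For the intersection of two arbitrary matroids, we obtain a $(1-\varepsilon)$-approximation with degree $O_\varepsilon(1/p)$. The best previous ratio with degree independent of the instance size was $3/7$. For weighted matching in general graphs, we obtain a $(1-\varepsilon)$-approximation with maximum degree $\mathrm{poly}(1/\varepsilon)/p$. The best previous ratio with degree $\mathrm{poly}(1/p)$ was $0.681$. In both results the dependence on $p$ is optimal.

## 1. Introduction

Let $E$ be a finite set with positive weights $w$. The feasible sets are either the common independent sets of two matroids $M_1,M_2$ or the matchings of a simple graph. Write $\Phi(A)$ for the maximum weight of a feasible subset of $A$.

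A random *active set* $R$ contains each $e$ independently with known probability $p_e\ge p$. Put $\mathrm{OPT}=\mathbb E\,\Phi(R)$. A *sparsifier* is a possibly random set $Q$ chosen without seeing $R$. It is *$\alpha$-approximate* if $\mathbb E\,\Phi(Q\cap R)\ge\alpha\,\mathrm{OPT}$. It has *degree* $d$ if $\mathbb E|Q|$ is at most $d$ times the largest size of a feasible set. Any constant ratio requires degree $\Omega(1/p)$, already for a rank-one matroid or a star [1].

### Previous results

**Matroids.** Dughmi, Kalayci and Patel [1] obtained ratio $1-\varepsilon$ with degree $O_\varepsilon(1/p)$ for one matroid. For two matroids they obtained $3/7-\varepsilon$. Maehara and Yamaguchi [2] obtained $1/2-\varepsilon$, with a degree that grows with $|E|$ and with the largest weight. To my knowledge, no $(1-\varepsilon)$-approximate sparsifier of size-independent degree was known for two matroids, even with unit weights and $p=1/2$.

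**Matchings.** For unweighted graphs, the line of work [3, 4] culminated in Behnezhad's recent $(1-\varepsilon)$-approximation with degree $O(\varepsilon^{-2}p^{-1}+\varepsilon^{-3})$ [5]. For weighted graphs, Behnezhad and Derakhshan [6] obtained $1-\varepsilon$ with a degree superexponential in $1/p$. With degree $\mathrm{poly}(1/p)$, the best ratio was $0.681$, due to Derakhshan and Saneian [7], who ask how far it can be pushed.

### New results

Throughout, $\varepsilon\le1/8$.

**Theorem 1.** For any two matroids and any weights, there is a $(1-\varepsilon)$-approximate sparsifier that splits, in each matroid, into at most $C/p$ independent sets, where $C=\exp(\varepsilon^{-O(1/\varepsilon)})$. In particular, its degree is at most $C/p$. For weights in $\{1,\dots,W\}$ one can take $C=\exp(\mathrm{poly}(W/\varepsilon))$.

**Theorem 2.** Every edge-weighted simple graph has a $(1-\varepsilon)$-approximate matching sparsifier of maximum degree $\mathrm{poly}(1/\varepsilon)/p$.

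Both sparsifiers can be sampled in time polynomial in the input size, $1/p$ and $1/\varepsilon$, given independence oracles. For unweighted graphs, [5] has a better polynomial in $1/\varepsilon$. I do not know whether $C$ in Theorem 1 can be made polynomial in $1/\varepsilon$.

The algorithm is essentially the marginal-sampling algorithm of [1], oversampled by a constant factor. The main work is the following statement.

**Theorem 3.** Let the weights lie in $\{1,\dots,W\}$. Let $I\subseteq R$ be any random feasible set, and put $q_e=\Pr[e\in I]$. Let $Z$ contain each $e$ independently with probability $\min(p_e,Cq_e)$. Then $\mathbb E\,\Phi(Z)\ge(1-\varepsilon)\,w\cdot q$, where

- **(a)** $C=\exp(\mathrm{poly}(W/\varepsilon))$ for matroid intersection;
- **(b)** $C=\mathrm{poly}(W/\varepsilon)$ for matching.

### Method

Part of our method resembles the kernelization technique of Huang, Kakimura, Kobayashi and Terao [8]. They sample the parts of a partition matroid at a low rate and respond greedily in the other matroid. They extend this to transversal matroids by splitting each element according to the vertex it is matched to.

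Both steps have analogues here, on the dual side. Sampling parts on one side and setting prices greedily on the other compresses all dual solutions into a small family (Section 3). The fundamental circuits of an optimal solution supply parts for two arbitrary matroids (Section 4). This description is accurate only for small random perturbations, so we apply it to one small block of the randomness at a time (Section 5).

Section 3 is also related to graph containers and to the analysis of stochastic vertex cover in [9]. Section 5 uses a leave-one-out count in the style of Clarkson and of Gärtner and Welzl. Its random contraction resembles the pinning arguments of Montanari and of Raghavendra and Tan.

## 2. Preliminaries

We assume that every singleton of the input is feasible and that $1/\varepsilon$ is an integer. Losses of $O(\varepsilon)$ are removed by rescaling $\varepsilon$. For vectors, $|x|$ is the sum of the entries and $\wedge$ is the coordinatewise minimum.

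Let $Z(\lambda)$ contain each $e$ independently with probability $1-\exp(-\lambda_e)$. Put $\mu_e=-\ln(1-p_e)\in(0,\infty]$, so that $R$ is distributed as $Z(\mu)$.

We use three standard tools. For the first two, see [10].

- **Edmonds' theorems.** The intersection of two matroid independence polytopes is the convex hull of the common independent sets. A set $Q$ splits into $d$ independent sets if and only if $\mathbf 1_Q/d$ lies in the independence polytope. The matching polytope is described by nonnegativity, degree and odd-set constraints.
- **Frank's weight splitting.** If $O$ is a maximum-weight common independent set, then $w=w^1+w^2$, where $O$ is a maximum $w^i$-weight independent set of $M_i$ for $i=1,2$.
- **Bounded differences.** Let $G_1,\dots,G_N$ be functions of $m$ independent variables, each changing by at most $W$ when one variable changes. McDiarmid's moment generating function bound gives
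$$\min_i\mathbb E\,G_i\le\mathbb E\min_iG_i+W\sqrt{m\ln N/2}.\tag{1}$$

**Lemma 4.** Let $x$ lie in the independence polytope of a matroid. Take $\mathrm{Pois}(tx_e)$ parallel copies of each $e$, independently. After deleting at most $|x|\,\mathbb E(\mathrm{Pois}(t)-d)_+$ copies in expectation, the rest split into $d$ independent sets.

*Proof.* Let copies of $e$ arrive at rate $x_e$ during $[0,t]$. Put each copy into the first of the sets $F_1,F_2,\dots$ that stays independent. Let $s_i(\tau)$ be the expected number of copies outside $F_1,\dots,F_i$ at time $\tau$.

A copy rejected by $F_i$ lies in its span, and $x(\operatorname{span}F_i)\le|F_i|$. Hence $s_i'\le\mathbb E|F_i|=s_{i-1}-s_i$, with $s_i(0)=0$ and $s_0(\tau)=\tau|x|$. The functions $|x|\,\mathbb E(\mathrm{Pois}(\tau)-i)_+$ satisfy the same relations with equality. Induction on $i$ finishes the proof. ∎

We have $\mathbb E(\mathrm{Pois}(K)-K)_+\le\sqrt K/2$. Apply Lemma 4 to both matroids with $t=d=K$, and divide the surviving multiplicities by $K$. By Edmonds' theorem, every $x$ in both polytopes satisfies
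$$\mathbb E\,\Phi(Z(Kx))\ge w\cdot x-W|x|/\sqrt K.\tag{2}$$

## 3. Sampling slots

Consider a set $U$ of $r$ *left slots*, a set $V$ of $r$ *right slots*, and an extra symbol $0$ that is not a slot. A *price vector* is a vector $y\in\{0,\dots,W\}^{U\cup V}$, extended by $y_0=0$.

A *type* is a triple $(u,v,k)$ with $u\in U\cup\{0\}$, $v\in V\cup\{0\}$ and $k\in\{1,\dots,W\}$. The vector $y$ *violates* this type if $y_u+y_v<k$.

**Lemma 5.** For every $\delta\in(0,1)$ there is $L=\mathrm{poly}(W/\delta)$ with the following property. Suppose that:

- $S=(S_1,\dots,S_m)$ has independent coordinates.
- A cost $c(y,S)$ changes by at most $W$ when one $S_i$ changes, and increases by at most $1$ when one price increases by $1$.
- $\mathcal J$ is a random multiset of types, arbitrarily correlated with $S$, that uses each slot at most once.

Define the *mass* of a type as its expected multiplicity in $\mathcal J$. Let $\xi(y)$ be the total mass violated by $y$, and let $\mathrm{viol}(y,\mathcal J)$ count the members of $\mathcal J$ violated by $y$. Then every map $S\mapsto y(S)$ satisfies
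$$\mathbb E\min_y\big[c(y,S)+W\,\mathrm{viol}(y,\mathcal J)\big]\le\mathbb E\,c(y(S),S)+\delta(r+m)+L\,\mathbb E\,\xi(y(S)).$$

*Proof.* Put $\rho=\delta/(5W^2)$, $\theta=\rho^6/(2W^2)$ and $\bar\xi=\mathbb E\,\xi(y(S))$. The types $(0,0,k)$ are always violated, so their total mass is at most $\bar\xi$.

Call any other type *heavy* if $u,v\ne0$ and its mass is at least $\theta$, and *light* otherwise. Let $h(y)$ be the number of heavy types violated by $y$. Then $h(y)\le\xi(y)/\theta$.

**Sampling.** Choose $T\subseteq V$ by keeping each slot independently with probability $\rho^2$. Fix a price vector $y$. For $u\in U$ and $a\in\{0,\dots,W\}$, let $D_u(a)$ be the mass of the light types $(u,v,k)$ with $a+y_v<k$.

Define an unbiased estimate $\hat D_u(a)$ by multiplying the mass of each such type by $1$ if $v=0$, by $\rho^{-2}$ if $v\in T$, and by $0$ otherwise. Now define a price vector $z$ greedily:

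- For $u\in U$, let $z_u$ be the least $a$ with $\hat D_u(a)\le\rho^2$.
- For $v\in V$, let $z_v$ be the least $b$ such that the light types $(u,v,k)$ with $z_u+b<k$ have total mass at most $\rho$.

The value $W$ always qualifies. The vector $z$ depends only on $T$ and $y|_T$. So, as $y$ varies, $z$ ranges over a family $\mathcal Z_T$ of at most $(W+1)^{|T|}$ vectors.

Each $z\in\mathcal Z_T$ violates light mass at most $2\rho r$. The second rule bounds the mass with $v\ne0$, and the first bounds the mass with $v=0$.

**The vector $z$ rarely exceeds $y$.** If $z_u>y_u$, then $\hat D_u(y_u)>\rho^2$. By Markov's inequality, the expected number of such $u$ is at most $\xi(y)/\rho^2$.

The total mass at a slot is at most $1$, and the light mass on a pair of slots is at most $W\theta$. Hence $\operatorname{Var}\hat D_u(a)\le W\theta/\rho^2$, and
$$\mathbb E_T\max_a|\hat D_u(a)-D_u(a)|\le\sqrt{(W+1)W\theta/\rho^2}\le\rho^2.$$
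Therefore $\mathbb E_TD_u(z_u)\le2\rho^2$. Including the types with $u=0$, the light types with $z_u+y_v<k$ have expected mass at most $2\rho^2r+\xi(y)$. Every $v$ with $z_v>y_v$ carries more than $\rho$ of this mass. Altogether,
$$\mathbb E_T\,\#\{\text{slots where }z>y\}\le2\rho r+2\xi(y)/\rho^2.\tag{3}$$

**One vector $z$ serves all $S$.** Define
$$G_z(S)=\min_{y\ge z}\,[c(y,S)+Wh(y)].$$
A vector $y\ge z$ violates only types that $z$ violates, and a heavy type occurs at most once in $\mathcal J$. So for every fixed $z\in\mathcal Z_T$, the left side of the lemma is at most $\mathbb E\,G_z+W(2\rho r+\bar\xi)$. By (1),
$$\min_{z\in\mathcal Z_T}\mathbb E\,G_z\le\mathbb E\min_{z\in\mathcal Z_T}G_z+W\sqrt{m|T|\ln(W+1)/2}.$$
The last term has mean at most $W^2\rho(r+m)$ over $T$.

To bound the inner minimum, take the $z$ built from $y(S)$ and evaluate at the coordinatewise maximum of $z$ and $y(S)$. By (3), the mean over $S$ and $T$ is at most
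$$\mathbb E\,c(y(S),S)+W\bar\xi/\theta+W(2\rho r+2\bar\xi/\rho^2).$$
The errors sum to at most $5W^2\rho(r+m)+5W^3\rho^{-6}\bar\xi$. ∎

## 4. Slots for arbitrary matroids

In this section the matroids may have loops. For $B\subseteq E$, let $O=O(B)$ be the first maximum-weight common independent subset of $B$ in a fixed ordering of $2^E$. The left and right slots are two copies of $O$.

For a non-loop $e$ of $M_i$, let $N_i(e)$ be the unique minimal subset of $O$ that spans $e$ in $M_i$. If $O$ does not span $e$, put $N_i(e)=\{0\}$. We read $N_1(e)$ on the left and $N_2(e)$ on the right. Define
$$y(e)=\min_{u\in N_1(e)}y_u+\min_{v\in N_2(e)}y_v,\qquad\mathrm{def}_y(e)=(w_e-y(e))_+.$$
The two minima are the *left price* and the *right price* of $e$. If $e$ is a loop of either matroid, put $\mathrm{def}_y(e)=0$.

**Assignment property.** For every common independent set $J$, one can choose $u(e)\in N_1(e)$ and $v(e)\in N_2(e)$ for all $e\in J$ so that no slot is used twice. Indeed, any $J'\subseteq J\cap\operatorname{span}_iO$ is spanned by $\bigcup_{e\in J'}N_i(e)$. That union therefore has at least $|J'|$ elements, and Hall's theorem applies.

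For $g,f\in E\cup\{*\}$, let $\Phi^{g,f}(B)$ be the optimum after contracting $g$ in $M_1$ and $f$ in $M_2$. A contracted element becomes a loop. Contracting $*$ or a loop does nothing. Put
$$\sigma(g,f)=\Phi(B)-\Phi^{g,*}(B)-\Phi^{*,f}(B)+\Phi^{g,f}(B).$$

**Lemma 6.** For every $B$ and every sequence $S=(f_1,\dots,f_m)$ of elements, one can choose a price vector $y=y(B,S)$ so that:

1. $\mathrm{def}_y(e)=0$ for all $e\in B$.
2. $\displaystyle|y|+\sum_t\mathrm{def}_y(f_t)\le\Phi(B)+\sum_t[\Phi(B+f_t)-\Phi(B)]+\sum_{t\ne t'}\sigma(f_t,f_{t'})$.
3. For all but at most $3|O|$ elements $e\in B$, deleting $e$ from $B$ changes neither $O$ nor $y$.

*Proof.* Put $w_0=0$ and build a digraph on $O\cup\{0\}$ with the following arcs:

- For each $o\in O$, an arc $o\to0$ of length $0$ and an arc $0\to o$ of length $w_o$.
- For each $e\in B$ that is a loop in neither matroid, each $u\in N_1(e)$ and each $v\in N_2(e)$, an arc $u\to v$ of length $w_v-w_e$.

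A *potential* is a real function $a$ with $a_0=0$ and $a_v\le a_u+\text{length}$ for every arc $u\to v$. It gives the left copy of $o$ the price $a_o$ and the right copy the price $w_o-a_o$. These prices sum to $\Phi(B)$. The arc inequalities say exactly that the prices are nonnegative and that property 1 holds.

A potential exists if and only if $O$ is optimal in $B$. If $O$ is optimal, take $a=w^1|_O$ from Frank's theorem. Conversely, given a potential, the assignment property bounds the weight of every feasible subset of $B$ by the sum of the prices. This criterion holds for real weights too.

In particular, there are no negative cycles. Let $d$ denote distance in the digraph.

**Distances as contraction costs.** Put $N_i(*)=\{0\}$. Let $g$ be $*$ or a non-loop of $M_1$, and let $f$ be $*$ or a non-loop of $M_2$. Define
$$P_f(x)=\min_{v\in N_2(f)}[w_v+d(v,x)],\qquad\kappa(g,f)=\min_{u\in N_1(g)}P_f(u).$$
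Then $a^f=P_f-P_f(0)$ is an integer potential, and $P_f(0)=\kappa(*,f)$. Since $P_f(v)\le w_v$ for $v\in N_2(f)$, under $a^f$ we have
$$\text{left price of }g=\kappa(g,f)-\kappa(*,f),\qquad\text{right price of }f\ge\kappa(*,f).\tag{4}$$
Every potential satisfies $a_u+w_v-a_v\le w_v+d(v,u)$. Together with (4), this shows that $\kappa(g,f)$ is the maximum, over all potentials, of the left price of $g$ plus the right price of $f$.

Add to $B$ a new element of weight $\tau>0$ that is parallel to $g$ in $M_1$ and to $f$ in $M_2$. For $*$, make it a coloop instead. By the criterion above, $O$ stays optimal exactly when $\tau\le\kappa(g,f)$. By the definition of contraction, it stays optimal exactly when $\tau+\Phi^{g,f}(B)\le\Phi(B)$. Both thresholds are nonnegative, so
$$\kappa(g,f)=\Phi(B)-\Phi^{g,f}(B).$$

It follows that $\sigma(g,f)=\kappa(g,*)+\kappa(*,f)-\kappa(g,f)$. This is nonnegative by the triangle inequality through $0$. In the excluded loop cases $\sigma(g,f)=0$, so $\sigma\ge0$ always.

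**The price vector.** Let $a$ be the pointwise minimum of the $a^f$, where $f$ ranges over $*$ and the entries of $S$ that are loops in neither matroid. A minimum of potentials is a potential. Let $y$ be its price vector. Property 1 holds.

Let $g=f_t$ be a loop in neither matroid. By (4),
$$y(g)\ge\min_f\,[\kappa(g,f)-\kappa(*,f)+\kappa(*,g)].$$
For $f=f_t$ the bracket equals $\kappa(g,g)$. For any other $f$ it equals $\kappa(g,g)+\sigma(g,g)-\sigma(g,f)$. Since $\sigma\ge0$ and $\sigma(g,*)=0$,
$$\mathrm{def}_y(g)\le(w_g-\kappa(g,g))_++\sum_{t'\ne t}\sigma(g,f_{t'}).$$
The first term equals $\Phi(B+g)-\Phi(B)$. Summing over $t$ gives property 2.

The distances $d(v,0)$, which determine all the offsets $P_f(0)$, are realized by a shortest-path tree with $|O|$ arcs. Given these offsets, $a$ is a multi-source distance function, realized by a forest with at most $|O|$ arcs. Each arc comes from at most one element. Deleting an element that is outside $O$ and supplies none of these arcs preserves $O$, the offsets and $a$. This is property 3. ∎

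## 5. Decoupling

The next lemma replaces sampling rates that depend on the active set by a constant multiple of their mean.

**Lemma 7.** For every $\eta\in(0,1)$ there is $C_\eta=\exp(\mathrm{poly}(W/\eta))$ with the following property for matroid intersection. Let $A,H,F\subseteq E$ be disjoint, with $\mu(H)<\infty$. Let $R_H=R\cap H$, and let $\nu\in\mathbb R_{\ge0}^F$ be a function of $R_H$. Then
$$\mathbb E\,\Phi\big(A\cup R_H\cup Z(\mu\wedge\nu)\big)\le(1+\eta)\,\mathbb E\,\Phi\big(A\cup R_H\cup Z(\mu\wedge C_\eta\mathbb E\nu)\big)+\eta\,\mu(H).$$
Here both samples $Z$ are taken on $F$ with fresh randomness.

*Proof.* The case $H=\emptyset$ is trivial. Otherwise, taking a direct sum of independent copies multiplies both sides by the number of copies. We may therefore assume that $\mu(H)$ is arbitrarily large in terms of $W$ and $\eta$. Put
$$s=\lceil16W/\eta\rceil,\quad b=s^2,\quad m=\lfloor\mu(H)/b\rfloor,\quad M=sm,\quad\delta=\frac{\eta}{8b},\quad D=\frac{3L}{\delta},$$
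where $L$ comes from Lemma 5. We prove the lemma with $C_\eta=D^b$.

**Blocks.** Let $\pi$ be the distribution on $H$ proportional to $\mu$. Write $R_H=\{X_1,\dots,X_P\}$, where the $X_t$ are independent samples from $\pi$ and $P$ is an independent Poisson variable of mean $\mu(H)$. Replacing $R_H$ by $\{X_1,\dots,X_{bm}\}$ inside $\Phi$, with $\nu$ left unchanged, alters each expectation by at most $W\,\mathbb E|P-bm|=o(\mu(H))$.

Split $X_1,\dots,X_{bm}$ into $b$ blocks of length $m$. For $0\le j<b$, let $\nu_j$ be the conditional mean of $\nu$ given the first $j$ blocks. Put $\nu_b=\nu$.

**Smoothing.** Independently of everything else, choose $i,i'$ independently and uniformly from $\{0,\dots,M-1\}$. Also draw independent samples $g_1,g_2,\dots$ and $Y_1,Y_2,\dots$ from $\pi$.

Contract $g_1,\dots,g_i$ in $M_1$, and write $\Phi'$ for the optimum in the resulting matroids. Make $Y_1,\dots,Y_{i'}$ available as extra elements. Together, these changes alter any optimum by at most $WM$. Define
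$$u_j=\mathbb E\,\Phi'\big(A\cup\{X_1,\dots,X_{bm}\}\cup\{Y_1,\dots,Y_{i'}\}\cup Z(\mu\wedge D^{b-j}\nu_j)\big).$$
We claim that for $1\le j\le b$,
$$u_j\le(1+2\delta)u_{j-1}+\delta m+2Wm^2/M.\tag{5}$$

This implies the lemma. Indeed, $(1+2\delta)^b\le1+\eta\le2$. Iterating (5) and undoing the smoothing gives a total additive error of at most
$$(7W/s+2\delta)\,bm+o(\mu(H))\le\eta\,\mu(H).$$

**Setting up (5).** Let $S$ be block $j$. Put $\lambda=\mu\wedge D^{b-j+1}\nu_{j-1}$ and $Z=Z(\lambda)$. Let $B$ consist of $A$, the other blocks, $Y_1,\dots,Y_{i'}$ and $Z$. Let $\mathcal B$ denote the information in the other blocks, the smoothing variables and $Z$. Then
$$S\text{ is independent of }\mathcal B,\qquad\mathbb E[\nu_j\mid\mathcal B]=\nu_{j-1},\qquad u_{j-1}=\mathbb E\,\Phi'(B\cup S).$$

Call $e\in F$ *saturated* if $\lambda_e=\mu_e$. Generate the sample $Z'$ in the definition of $u_j$ by thinning $Z$ on saturated elements and using fresh coins on the others. Then $u_j\le\mathbb E\,\Phi'(B\cup S\cup Z')$. The set $Z'\setminus Z$ contains only unsaturated elements, and each unsaturated $e$ satisfies
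$$\Pr[e\in Z'\mid\mathcal B]\le D^{b-j}\nu_{j-1,e}=\lambda_e/D.\tag{6}$$

Condition on $\mathcal B$, and use the slots of $O=O(B)$ in the contracted matroids. Let $J$ be optimal in $B\cup S\cup Z'$, and assign slots to it by the assignment property. Let $\mathcal J$ consist of the types $(u(e),v(e),w_e)$ for $e\in J\setminus(B\cup S)$. Put
$$c(y,S)=|y|+\sum_{e\in B}\mathrm{def}_y(e)+\sum_{t=1}^m\mathrm{def}_y(S_t).$$

No slot is used twice, so $w(J)\le c(y,S)+W\,\mathrm{viol}(y,\mathcal J)$ for every $y$. Apply Lemma 5 with the map $S\mapsto y^*=y(B,S)$, and average over $\mathcal B$:
$$u_j\le\mathbb E\,c(y^*,S)+\delta(\mathbb E|O|+m)+L\,\mathbb E\,\xi(y^*).\tag{7}$$

**The violated mass.** If $y$ violates the type of $e$, then $\mathrm{def}_y(e)>0$. So (6) gives
$$\xi(y^*)\le\frac1D\sum_{e\text{ unsaturated}}\lambda_e\,\mathbf 1[\mathrm{def}_{y^*}(e)>0].$$

Now fix all blocks and all smoothing variables, leaving $Z$ random. Let $\mathcal E_e$ be the event that $e$ has positive deficiency when $O$ and $y$ are computed from $B-e$. This event is independent of whether $e\in Z$. By Lemma 6(1), $\mathrm{def}_{y^*}(e)>0$ holds exactly when $e\notin Z$ and $\mathcal E_e$ occurs.

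Since $\lambda_e\exp(-\lambda_e)\le1-\exp(-\lambda_e)$, we obtain
$$\lambda_e\Pr[\mathrm{def}_{y^*}(e)>0]\le\Pr[e\in Z\text{ and }\mathcal E_e].$$
By Lemma 6(1) and (3), at most $3|O|$ elements of $Z$ satisfy $\mathcal E_e$. Therefore
$$L\,\mathbb E\,\xi(y^*)\le3L\,\mathbb E|O|/D=\delta\,\mathbb E|O|.\tag{8}$$

**The cost.** We bound the two sums in Lemma 6(2). Let $f,g$ be fresh independent samples from $\pi$.

Let $\phi_k\in[0,W]$ be the expected loss in $\Phi'(B)$ from contracting $f$ in $M_2$, given $i=k$. The set $B$ is independent of $i,g_1,g_2,\dots$, and $g$ is distributed as $g_{k+1}$. Hence $\mathbb E[\sigma(g,f)\mid i=k]=\phi_k-\phi_{k+1}$. Averaging over $k$ telescopes, and gives
$$\mathbb E\,\sigma(g,f)\le W/M.$$

Let $\Delta_k\in[0,W]$ be the expected gain in $\Phi'(B)$ from adding $Y_{k+1}$, when $B$ is formed with exactly $Y_1,\dots,Y_k$. Then
$$\mathbb E[\Phi'(B+f)-\Phi'(B)]=\frac1M\sum_{k=0}^{M-1}\Delta_k,\qquad\mathbb E[\Phi'(B\cup S)-\Phi'(B)]=\sum_{t=0}^{m-1}\frac1M\sum_{k=0}^{M-1}\Delta_{k+t}.$$
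Shifting the averaging window by $t$ changes the average by at most $tW/M$. Lemma 6(1) and (2) now give
$$\mathbb E\,c(y^*,S)\le\mathbb E\,\Phi'(B\cup S)+2Wm^2/M.\tag{9}$$

All weights are at least $1$, so $\mathbb E|O|\le u_{j-1}$. Combining (7), (8) and (9) proves (5). ∎

## 6. Proof of Theorem 3(a)

Put $K=(W/\varepsilon)^2$ and $\eta=\varepsilon/K$. For the analysis only, we reveal parts of $R$ in rounds. Let $q^s$ be the conditional mean of $\mathbf 1_I$ after $s$ rounds, so that $q^0=q$. In round $s$, reveal the activity of
$$H_s=\{e\text{ not yet revealed}:Kq^{s-1}_e>\mu_e\}.$$
These sets are disjoint, and $H_s$ is determined before round $s$. Hence
$$\sum_s\mathbb E\,\mu(H_s)\le K\sum_s\mathbb E|I\cap H_s|\le K|q|\le K\,w\cdot q.\tag{10}$$
By disjointness, there is also a fixed $\ell\in\{0,\dots,1/\varepsilon-1\}$ with $\mathbb E\,w(I\cap H_{\ell+1})\le\varepsilon\,w\cdot q$.

Let $A_s$ be the set of active elements revealed in the first $s$ rounds. Define
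$$v_s(C)=\mathbb E\,\Phi\big(A_s\cup Z(\mu\wedge Cq^s)\big),$$
where $Z$ is a fresh sample on the elements still unrevealed after round $s$.

Condition on the first $\ell$ rounds. Let $x$ be $q^\ell$ with its coordinates in $H_{\ell+1}$ set to zero. This vector lies in both matroid polytopes and vanishes on revealed inactive elements. On unrevealed elements it satisfies $Kx\le\mu\wedge Kq^\ell$. So (2), averaged over the first $\ell$ rounds, gives
$$v_\ell(K)\ge(1-2\varepsilon)\,w\cdot q.$$

Next condition on the first $s-1$ rounds. The unrevealed elements keep their original product distribution. The vector $q^s$ is a function of $R\cap H_s$ with mean $q^{s-1}$. For $C\ge K$, we have $\mu\wedge C_\eta Cq^{s-1}=\mu$ on $H_s$. Lemma 7, with $A=A_{s-1}$, $H=H_s$ and $\nu=Cq^s$, therefore yields
$$v_s(C)\le(1+\eta)\,v_{s-1}(C_\eta C)+\eta\,\mathbb E\,\mu(H_s).$$

Iterating and using (10),
$$(1-2\varepsilon)\,w\cdot q\le(1+\eta)^\ell\big(v_0(KC_\eta^\ell)+\varepsilon\,w\cdot q\big).$$
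Since $\eta\ell\le\varepsilon$, we get $v_0(C)\ge(1-O(\varepsilon))\,w\cdot q$ for $C=KC_\eta^{1/\varepsilon}=\exp(\mathrm{poly}(W/\varepsilon))$. Finally, $Z(\mu\wedge Cq)$ contains each $e$ with probability at most $\min(p_e,Cq_e)$, and $\Phi$ is monotone. ∎

## 7. Proof of Theorem 3(b)

For graphs, the vertices supply the slots, and one application of Lemma 5 suffices.

**Buckets.** Put $k=|q|$, so $k\le w\cdot q$, and assume $k>0$. By taking many disjoint independent copies, we may assume that $k\ge1$ and $\mathbb E|I|^2\le2k^2$.

As in the vertex sparsification of Assadi, Khanna and Li [11], hash the vertices uniformly into $r=\lceil8Wk/\varepsilon\rceil$ buckets. Delete from $I$ every edge with an endpoint that shares its bucket with another vertex covered by $I$. The expected weight lost is at most $4W\,\mathbb E|I|^2/r\le\varepsilon k$.

Fix a hash function achieving this bound. Rename the remaining matching and its marginals as $I$ and $q$. This only decreases the sampling probabilities. Call an edge set *proper* if it is a matching whose endpoints all lie in distinct buckets. Now $I$ is always proper.

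Multiply all weights by $\lceil r/(\varepsilon k)\rceil$. They are now bounded by some integer $W'=\mathrm{poly}(W/\varepsilon)$. A loss of $O(r)$ in the new units is a loss of $O(\varepsilon k)$ in the old ones.

**A linear program.** Let $L$ come from Lemma 5 with weight bound $W'$ and $\delta=1/2$. Put
$$D=2W'L,\qquad\beta=\min(W'^{-2},\varepsilon^2/2),\qquad C=D/\beta,\qquad H=\{e:Cq_e\ge p_e\}.$$
Let $\mathrm{LP}$ be the maximum of $w\cdot(x'+x'')$ subject to the following constraints:

- $x'$ is a convex combination of proper subsets of $R\cap H$.
- $x''$ is supported outside $H$, with $0\le x''\le Dq$.
- Every bucket has total load at most $1$.

For bucket prices $\pi\ge0$, let $\pi(e)$ be the sum of the prices at the two ends of $e$. Lagrangian duality gives $\mathrm{LP}=\min_\pi g(\pi)$, where
$$g(\pi)=|\pi|+\max_{F\subseteq R\cap H\text{ proper}}\sum_{e\in F}(w_e-\pi(e))+D\sum_{e\notin H}q_e(w_e-\pi(e))_+.$$
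Cap a minimizer at $W'$ and round it up. The resulting integer vector $\pi^*$ satisfies $g(\pi^*)\le\mathrm{LP}+r\le2W'r$.

Orient the edges arbitrarily. Give each bucket a left and a right slot, so that each edge has a type. Let $\mathcal J$ consist of the types of $I\setminus H$. For a price vector $y$, put $c(y,S)=g(\pi)$, where $\pi$ takes the larger of the two prices of each bucket.

Here $S$ has $r$ coordinates. Each records the activity of the edges of $H$ whose tail lies in one bucket. A proper set contains at most one such edge, so the hypotheses of Lemma 5 hold.

For every $y$ we have $w(I)\le c(y,S)+W'\mathrm{viol}(y,\mathcal J)$. Let $y(S)$ equal $\pi^*$ on both sides. Its violated mass is at most $g(\pi^*)/D\le r/L$. Lemma 5 gives
$$w\cdot q\le\mathbb E\,\mathrm{LP}+3r.$$

**Rounding.** Couple $Z$ and $R$ so that $Z\cap H=R\cap H$, and take an optimal pair $x',x''$. For $e\notin H$, replace $x''_e$ by $x''_e/(Cq_e)$ if $e\in Z$, and by $0$ otherwise. This preserves expectations, and each new value is at most $\beta$.

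Each bucket load has mean at most $1$ and variance at most $\beta$. Decreasing $x''$ to restore the bucket constraints therefore costs at most $W'r\sqrt\beta\le r$ in expectation.

The resulting vector satisfies the degree constraints. Because the graph is simple, its total on the edges inside an odd set of $t\ge3$ vertices is at most
$$\min\Big\{\frac t2,\ (1+\beta t)\frac{t-1}2\Big\}\le(1+\varepsilon)\frac{t-1}2.$$
Here we use the first term when $t\ge1+1/\varepsilon$ and the second otherwise. Dividing by $1+\varepsilon$ puts the vector in the matching polytope of $Z$. Hence $\mathbb E\,\Phi(Z)\ge(w\cdot q-4r)/(1+\varepsilon)$, as required. ∎

## 8. Proofs of Theorems 1 and 2

Put $s=1/\varepsilon$, and define the weight classes $K_i=\{e:s^i\le w_e<s^{i+1}\}$. Suppose that the groups $E_j$ are unions of consecutive classes, with at least one whole class between any two groups. Then every set $A$ satisfies
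$$\Phi(A)\ge(1-4\varepsilon)\sum_j\Phi(A\cap E_j).\tag{11}$$

To see this, merge the optimal solutions of the groups from heaviest to lightest. Each kept element $e$ forces at most two deletions in each lighter group, one per matroid or endpoint. These deletions weigh at most $2w_e(\varepsilon+\varepsilon^2+\cdots)\le4\varepsilon w_e$ in total.

### Arbitrary weights in matroids

We use the shifting argument of Gupta and Peng [12]. Let $I$ be optimal in $R$, with marginals $q$. Discard the classes in the residue modulo $s$ that contributes least to $w\cdot q$. This loses at most $\varepsilon\,\mathrm{OPT}$ and leaves groups as in (11).

Within each group, scaling and rounding down gives integer weights at most $s^s$ and loses a factor of at most $1-\varepsilon$. Apply Theorem 3(a) to $I\cap E_j$ in each group, and then apply (11). Sampling with probabilities $\min(p_e,Cq_e)$ preserves $(1-O(\varepsilon))\mathrm{OPT}$, with $C=\exp(\varepsilon^{-O(1/\varepsilon)})$.

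### Arbitrary weights in graphs

We use an additive form of the matching composition lemma of Bernstein et al. [13], and include its proof. Put $P_i=K_{i-1}\cup K_i\cup K_{i+1}$.

**Lemma 8.** For edge sets $Z\subseteq R$, let $\gamma_i=\Phi(R\cap P_i)-\Phi(Z\cap P_i)$. Then
$$\Phi(R)-\Phi(Z)\le\sum_i\gamma_i+6\varepsilon\,\Phi(R).$$

*Proof.* Start with an optimal matching $M$ of $R$, and process the indices $i$ in decreasing order. In round $i$, call the edges of $(M\cap K_i)\setminus Z$ *bad*. Let $N$ be optimal in $Z\cap P_i$.

Switch $M$ along every component of $(M\cap P_i)\triangle N$ that contains a bad edge. A conflict can arise only where a path ends with an $N$-edge at a vertex covered by an edge $h\in M\setminus P_i$. Resolve each conflict before switching:

- If $h$ lies below $P_i$, delete it. Charge its weight to a bad edge of the path.
- If $h$ lies above $P_i$, shorten the path from that end until it ends with a bad edge. Charge $s^{i+1}$ to $h$.

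Switching $N$ along the same paths and cycles, and dropping the bad edge at each shortened end, gives a matching in $R\cap P_i$. So the switches cost $M$ at most $\gamma_i$, plus $s^{i+1}$ for each shortened end.

We only insert edges of $Z$. Thus every bad edge belongs to the initial matching, and the final matching lies in $Z$. A bad edge $e$ is charged at most $2\varepsilon w_e$. An edge $h$ charged by the second rule is never removed later, and its charges total at most $2w_h(\varepsilon+\varepsilon^2+\cdots)\le4\varepsilon w_h$. ∎

Let $q^i$ be the marginals of an optimum of $R\cap P_i$, and put $q=\sum_iq^i$. Applying (11) to each residue of $i$ modulo $4$ gives $w\cdot q\le8\,\mathrm{OPT}$.

The weights in each $P_i$ round to integers at most $s^4$. Let $Z\subseteq R$ be sampled with probabilities $\min(p_e,Cq_e)$. Theorem 3(b), with $C=\mathrm{poly}(1/\varepsilon)$, gives $\mathbb E\gamma_i\le2\varepsilon\,w\cdot q^i$. By Lemma 8, $\mathbb E\,\Phi(Z)\ge(1-O(\varepsilon))\mathrm{OPT}$.

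Next we bound the vertex loads of $q$. At each vertex, lay out the incident edges as consecutive intervals of lengths $q_e$, in order of decreasing weight. Each class occupies length at most $3$, so the weight falls by a factor of at least $s$ over any distance $7$.

Cut each layout at length $7j$, and reduce $q_e$ to the smaller of its two surviving lengths. This decreases $w\cdot q$ by at most $2\varepsilon^j\,w\cdot q$. It decreases $\mathbb E\,\Phi(Z)$ by at most $C$ times that amount. Since $C=\mathrm{poly}(1/\varepsilon)$, an absolute constant $j$ makes the loss $O(\varepsilon)\mathrm{OPT}$.

### The query set

By a *constraint* we mean one of the two matroids or, for graphs, the rank-one matroid on the edges at a vertex. In both settings we now have a vector $q$ and a constant $T=O(1)$, $T\ge1$, such that:

- $q/T$ lies in the polytope of every constraint;
- $w\cdot q=O(\mathrm{OPT})$;
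- sampling with probabilities $\min(p_e,Cq_e)$ preserves $(1-O(\varepsilon))\mathrm{OPT}$.

For integer weights at most $W$, Theorem 3(a) gives such a vector directly.

Let $Q_0$ contain each $e$ independently with probability $\min(1,Cq_e/p_e)$. Then $Q_0\cap R$ has the required distribution. It remains to prune $Q_0$. Put $t=2CT/p$, and assume without loss of generality that $C\ge3\ln(1/\varepsilon)$.

The indicator vector of the elements with $Cq_e/p\ge1/2$ is at most $t\,q/T$. In each constraint, these elements therefore split into $\lceil t\rceil$ independent sets. The remaining elements of $Q_0$ can be coupled inside $Z(t\,q/T)$, because $z\le1-\exp(-2z)$ for $0\le z\le1/2$.

Put $d=\lceil2t\rceil$. In each constraint, greedily choose a maximum-weight subset of these remaining elements that is independent in the $d$-fold union of that matroid. We have
$$\mathbb E(\mathrm{Pois}(t)-d)_+\le\mathbb E\,2^{\mathrm{Pois}(t)-2t}=(\mathrm e/4)^t\le\varepsilon.$$
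Apply Lemma 4 to the elements above each weight threshold, and integrate over the thresholds. Each element belongs to two constraints, so the expected total weight rejected is at most $2\varepsilon\,w\cdot q$.

Let $Q$ be $Q_0$ with all rejected elements removed. It is $(1-O(\varepsilon))$-approximate, and it splits into $O(C/p)$ independent sets in every constraint. For graphs, this bounds the maximum degree. For matroids, Edmonds' intersection theorem shows that $|Q|$ is at most $O(C/p)$ times the largest size of a common independent set.

### Running time

The only quantities not yet computed are the marginals of an optimum: for the whole matroid instance, or for each nonempty $P_i$. Let $n=|E|$. Replace each such vector $q$ by the average $\hat q$ of $O\big(\frac n{\varepsilon p}\log\frac n\varepsilon\big)$ independently simulated optima.

By Chernoff bounds, with probability at least $1-\varepsilon$ we have $2\hat q_e\ge q_e$ whenever $q_e\ge\varepsilon p/n$, for all these vectors at once. The other elements contribute at most $\varepsilon p\max_ew_e$, which is at most an $\varepsilon$ fraction of the expected optimum of that instance. Remove them from $I$ in the analysis, and double $C$.

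The vector $\hat q$ satisfies the same polytope constraints as $q$, and $\mathbb E\hat q=q$. All pruning bounds therefore still hold in expectation. Weighted matroid intersection, weighted matching and matroid union are solvable in polynomial time. This completes the proofs of Theorems 1 and 2. ∎

## References

1. S. Dughmi, Y. H. Kalayci, N. Patel. On sparsification of stochastic packing problems. ICALP 2023. arXiv:2211.07829.
2. T. Maehara, Y. Yamaguchi. Stochastic packing integer programs with few queries. arXiv:1707.04020.
3. S. Behnezhad, M. Derakhshan, M. Hajiaghayi. Stochastic matching with few queries: $(1-\varepsilon)$ approximation. STOC 2020.
4. A. Azarmehr, S. Behnezhad, A. Ghafari, R. Rubinfeld. Stochastic matching via in-n-out local computation algorithms. STOC 2025.
5. S. Behnezhad. Stochastic matching with polynomial degree. arXiv:2611.03367.
6. S. Behnezhad, M. Derakhshan. Stochastic weighted matching: $(1-\varepsilon)$ approximation. FOCS 2020.
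7. M. Derakhshan, M. Saneian. Query efficient weighted stochastic matching. arXiv:2311.08513.
8. C.-C. Huang, N. Kakimura, Y. Kobayashi, T. Terao. Polynomial kernels with reachability for weighted $d$-matroid intersection. arXiv:2603.17345.
9. J. van den Brand et al. An optimal algorithm for stochastic vertex cover. arXiv:2603.27795.
10. A. Schrijver. *Combinatorial Optimization: Polyhedra and Efficiency*. Springer, 2003. Chapters 25, 41 and 42.
11. S. Assadi, S. Khanna, Y. Li. The stochastic matching problem with (very) few queries. EC 2016.
12. M. Gupta, R. Peng. Fully dynamic $(1+\varepsilon)$-approximate matchings. FOCS 2013.
13. A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford, T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.
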